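\documentclass[11pt]{amsart}
\usepackage[margin=1.4in, centering]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[parfill]{parskip}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Homeo}{Homeo}

\theoremstyle{plain}
\newtheorem*{ThmA}{Theorem~\ref*{thm:infinite}}
\newtheorem*{ThmB}{Theorem~\ref*{thm:finite}}
\newtheorem*{ThmC}{Theorem~\ref*{thm:rigid}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}

\title[The growth gap for roughly transitive graphs]{Roughly transitive graphs have no growth exponents between one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

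\begin{document}

\begin{abstract}
It has been an open problem to determine how slowly a roughly transitive graph can grow without being quasi-isometric to a line.
We show that the critical exponent is two, both for infinite graphs and for scaling limits of finite graphs.
The main ingredient is a compactness theorem for quasisymmetric maps of spaces of dimension less than two that requires no bound on distortion; it also shows that a one-ended hyperbolic group whose boundary has conformal dimension less than two and no local cut points has a uniform group of quasi-isometries.
\end{abstract}

\maketitle

\section{Introduction}

A connected graph \( G \) is \( K \)-\emph{roughly transitive} if for any two vertices \( x \) and \( y \) there is a \( K \)-quasi-isometry \( f \co G \to G \) with \( f(x) = y \), and it is \emph{roughly transitive} if this holds for some \( K \).
For background on these graphs see \cite{Benjamini,CT,ET}.

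Vertex-transitive graphs are roughly transitive, as are nets in homogeneous Riemannian manifolds and nets in uniformly quasiconformally homogeneous hyperbolic surfaces.
The infinite example of slowest growth is \( \bz \), and the subject of this paper is what comes next:

\begin{quote}
\emph{How slowly can an infinite roughly transitive graph grow without being quasi-isometric to \( \bz \)?}
\end{quote}

For vertex-transitive graphs the answer is ``quadratically'', by the theorems of Gromov \cite{Gromov} and Trofimov \cite{Trofimov}.
These theorems need a group acting with uniform constants, whereas the \( K \)-quasi-isometries of a graph are not closed under composition.
In fact, Elek and Tardos \cite{ET} found a roughly transitive graph of polynomial growth that is not quasi-isometric to any vertex-transitive graph.

To our knowledge, the best earlier result is due to Benjamini, Finucane and Tessera \cite[Theorem 3]{BFT}.
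They proved that there is an exponent \( \delta > 1 \), depending on \( K \), such that finite \( K \)-roughly transitive graphs with \( O(\diam^\delta) \) vertices converge, after rescaling, to a circle.
They also noted the counterpart for infinite graphs of bounded degree.
Since \( \bz^2 \) and the discrete tori rule out \( \delta = 2 \), this leaves open the range between their exponent and \( 2 \).
Our main theorems cover all of this range, for every \( K \).
Write \( V(x,r) \) for the number of vertices at distance at most \( r \) from \( x \).

\begin{ThmA}
Let \( G \) be an infinite roughly transitive graph and let \( o \) be a vertex.
If
\[
\liminf_{r\to\infty} \frac{\log V(o,r)}{\log r} < 2,
\]
then \( G \) is quasi-isometric to \( \bz \).
\end{ThmA}

\begin{ThmB}
Let \( G_j \) be finite \( K \)-roughly transitive graphs with \( |G_j| \to \infty \).
If \( |G_j| = O(\diam(G_j)^\delta) \) for some \( \delta < 2 \), then the graphs \( G_j \), rescaled to have diameter one, converge to a circle in the Gromov--Hausdorff sense.
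\end{ThmB}

The exponent is sharp in both theorems, and no bound on degrees is assumed.
The proofs are not effective, and they do not reach growth functions such as \( r^2/\log r \); see Question~\ref{q:borderline}.

Our starting point is the work of Basmajian and Vlamis on quasiconformally homogeneous ladder surfaces \cite{BV}.
They use homogeneity to copy a single separating curve along a distance-minimizing geodesic, and deduce that the whole surface lies near that geodesic \cite[Lemma 4.2 and Proposition 4.6]{BV}.
We apply this idea to a single separating point in a scaling limit of the graph.
In return, the topological hypothesis in their theorem can be replaced by one on growth:

\begin{cor}
Let \( S \) be a non-compact, uniformly quasiconformally homogeneous hyperbolic surface.
If, for some \( \delta < 2 \) and arbitrarily large \( r \), the ball of radius \( r \) about a fixed point has area at most \( r^\delta \), then \( S \) is a ladder surface and is quasiconformally equivalent to a regular cover of a closed surface.
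\end{cor}

Indeed, the injectivity radius of \( S \) is bounded below \cite[Theorem 1.1]{BCMT} and uniformly quasiconformal maps are uniform quasi-isometries, so Theorem~\ref{thm:infinite} applies to a net in \( S \).
Thus \( S \) has two ends, and \cite[Section 1 and Theorem 4.1]{BV} gives the conclusion.

A ladder surface comes with a separating curve, but we have to extract our separating point from the growth hypothesis.
This is done by showing that, in dimension less than two, a space without such points is rigid.
Call a sequence of homeomorphisms \( g_n \) of a compact metric space \emph{normalized} if there are \( \ep > 0 \) and three-point sets \( T_n \) such that \( T_n \) and \( g_n(T_n) \) are \( \ep \)-separated for every \( n \).

\begin{ThmC}
Let \( Z \) be a compact, linearly connected metric space of Assouad dimension less than two and without local cut points.
Then every normalized sequence of quasisymmetric homeomorphisms of \( Z \) has a subsequence converging uniformly to a homeomorphism.
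\end{ThmC}

The maps are not assumed to be uniformly quasisymmetric.
This is what lets us pass from a transitive family of maps to the group it generates and then, as in \cite{Gromov}, invoke the solution of Hilbert's fifth problem.
An application to hyperbolic groups is given in Corollary~\ref{cor:groups}.

Rigidity of this kind was known for planar carpets of zero area bounded by uniformly relatively separated uniform quasicircles \cite{BKM,Bonk}, and for boundaries of certain hyperbolic buildings \cite{BP}.
The length--area estimate behind our proof is that of Schramm's transboundary extremal length \cite{Schramm} and of the carpet modulus of Bonk and Merenkov \cite{BM}.
Our spaces need not be planar, so we apply it to their images in the plane, and we control the holes of an image by a topologically defined energy.
The passage from an invariant energy to compactness is in the spirit of Ferrand \cite{Ferrand}.

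Theorem~\ref{thm:rigid} is proved first, in Section~\ref{sec:rigid}, and the theorems on graphs follow in Section~\ref{sec:ladders}.

\section{Preliminaries}

\subsection{Metric geometry}
General references are \cite{BBI,Heinonen}.
We write \( B(x,r) \) for an open ball and \( \bar B(x,r) \) for a closed ball.
A set is \( s \)-\emph{separated} if distinct points of it are at distance at least \( s \).
A \( K \)-\emph{quasi-isometry} is a map with \( K \)-dense image such that
\[
\frac1K d(x,y) - K \leq d(f(x),f(y)) \leq K d(x,y) + K
\]
for all \( x,y \).
Graphs are geodesic spaces with edges of length one, but quasi-isometries of graphs are taken to act on vertices.

A metric space is \( K \)-\emph{bi-Lipschitz homogeneous} if any point can be sent to any other by a \( K \)-bi-Lipschitz self-homeomorphism.
It is \( L \)-\emph{linearly connected}, where \( L \geq 1 \), if any two points \( x,y \) lie in a connected set of diameter at most \( L\,d(x,y) \).
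Such a space is connected and locally connected, and geodesic spaces are \( 1 \)-linearly connected.

A ball \( B(x,r) \) is \( (C,Q) \)-\emph{thin} if, for every \( 0 < s \leq r \), its \( s \)-separated subsets have at most \( C(r/s)^Q \) points.
Such a ball has Hausdorff dimension at most \( Q \).
A space has \emph{Assouad dimension less than two} if there are \( C \) and \( Q<2 \) such that all of its balls are \( (C,Q) \)-thin.

A homeomorphism \( g \) is \emph{quasisymmetric} if there is a homeomorphism \( \eta \) of \( [0,\infty) \) such that \( d(x,y) \leq t\, d(x,z) \) implies \( d(g(x),g(y)) \leq \eta(t)\, d(g(x),g(z)) \).
The quasisymmetric self-homeomorphisms of a space form a group.

\subsection{Cut points and ends}
In this subsection, \( X \) is a connected, locally connected, locally compact, separable metrizable space.
If \( X \) is also compact and has more than one point, it is a \emph{Peano continuum}.
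Every connected open set \( U \subset X \) is arcwise connected, and every compact subset of \( U \) lies in a continuum contained in \( U \); see \cite{Whyburn}.

A point \( p \) \emph{cuts} a connected open neighborhood \( U \) if \( U \ssm \{p\} \) is disconnected, and it is a \emph{local cut point} if it cuts some such neighborhood.
Every component of \( U \ssm \{p\} \) accumulates at \( p \).
Hence, if \( p \) cuts \( U \), then it cuts every smaller connected open neighborhood.

Suppose that \( X \) is a proper geodesic space with finitely many ends, and let \( o \in X \).
Adding one point for each end gives a Peano continuum \( \hat X \), to which every homeomorphism of \( X \) extends.
An end \( e \) has arbitrarily small neighborhoods \( \Omega \cup \{e\} \), where \( \Omega \) is a component of \( X \ssm \bar B(o,r_0) \) for some \( r_0 \); in particular, \( e \) is not a local cut point of \( \hat X \).
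For a fixed \( \Omega \) leading to no other end, the sets \( (\Omega \ssm \bar B(o,r)) \cup \{e\} \) also form a neighborhood basis at \( e \).

We will use the following form of the solution of Hilbert's fifth problem.

\begin{thm}[Montgomery--Zippin {\cite[Section 6.3]{MZ}}]
\label{thm:mz}
Let \( X \) be as above and of finite topological dimension.
If a second countable, locally compact group acts continuously, faithfully and transitively on \( X \), then it is a Lie group and \( X \) is a manifold.
\end{thm}

\section{Thin continua without local cut points are rigid}
\label{sec:rigid}

The aim of this section is the following theorem, together with a more flexible version of it, Proposition~\ref{prop:compact}.

\begin{thm}
\label{thm:rigid}
Let \( Z \) be a compact, linearly connected metric space of Assouad dimension less than two and without local cut points.
Then every normalized sequence of quasisymmetric homeomorphisms of \( Z \) has a subsequence converging uniformly to a homeomorphism.
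\end{thm}

Throughout the section, \( Z \) is a Peano continuum.

\subsection{A topological energy}
A \emph{dyadic interval} is an open interval of the form \( (i2^{-k},(i+1)2^{-k}) \), where \( k \geq 0 \) and \( 0 \leq i < 2^k \).
Let \( u \co Z \to [0,1] \) be a continuous surjection.
For a dyadic interval \( I \), let \( n_u(I) \geq 1 \) be the number of components of \( u^{-1}(I) \) that contain a point mapped to the midpoint of \( I \).
The \emph{energy} of \( u \) is
\[
E(u) = \sum_{I} \bigl(n_u(I)-1\bigr)\,|I|^2 \in [0,\infty].
\]
No metric on \( Z \) enters the definition, so
\begin{equation}
\label{eq:invariance}
E(u \circ g) = E(u) \quad \text{for every homeomorphism } g \text{ of } Z.
\end{equation}
We need a lower bound and an upper bound for the energy.

\begin{lem}
\label{lem:area}
Let \( u,v \co Z \to [0,1] \) have finite energy, and let \( F \) be the image of the map \( (u,v) \co Z \to [0,1]^2 \).
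If \( F \) contains the boundary of the square and has zero area, then \( E(u)E(v) \geq 1/256 \).
\end{lem}

\begin{proof}
Call the components of \( (0,1)^2 \ssm F \) \emph{holes}.
The projections of a hole \( H \) to the two axes are open intervals; denote their lengths by \( w(H) \) and \( h(H) \).

Let \( I \) be a dyadic interval with midpoint \( t \), and suppose there are \( m \) distinct holes whose projections to the first axis contain \( \bar I \).
We claim that \( n_u(I) \geq m+1 \).
Each of these holes contains a polygonal arc crossing the rectangle \( \bar I \times [0,1] \) from its left side to its right side.
The \( m \) arcs are disjoint and miss \( F \), and they divide the rectangle into \( m+1 \) regions, ordered from bottom to top.

Each region contains a point of \( F \) on the segment \( \{t\} \times [0,1] \).
For the bottom and top regions, take the endpoints of the segment.
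Any other region is crossed by a subsegment joining two consecutive arcs, and this subsegment meets \( F \) because the two arcs lie in different holes.
The image of a component of \( u^{-1}(I) \) is connected and misses the arcs, so it lies in a single region.
Preimages of our \( m+1 \) points therefore lie in distinct components, which proves the claim.

The first projection of any hole \( H \) contains the closure of a dyadic interval of length at least \( w(H)/4 \).
Assign one such interval to each hole.
By the claim, \( I \) is assigned to at most \( n_u(I)-1 \) holes, so \( \sum_H w(H)^2 \leq 16E(u) \).
In the same way, \( \sum_H h(H)^2 \leq 16E(v) \).
Since \( F \) has zero area,
\[
1 = \sum_H \operatorname{area}(H) \leq \sum_H w(H)h(H) \leq 16\sqrt{E(u)E(v)}. \qedhere
\]
\end{proof}

The upper bound is a packing argument, similar to the bound on the total persistence of a Lipschitz function in \cite{CEHM}.
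We will use it when \( Z = X \) and when \( Z = \hat X \).

\begin{lem}
\label{lem:lipschitz}
Let \( X \subset Z \) be a subspace carrying a compatible \( L \)-linearly connected metric.
Let \( u \co Z \to [0,1] \) be a continuous surjection that is \( (2/r) \)-Lipschitz on \( X \), and suppose that \( u^{-1}((0,1)) \) lies in a \( (C,Q) \)-thin ball of \( X \) of radius \( r \), where \( Q<2 \).
Then \( E(u) \) is bounded by a constant depending only on \( C \), \( Q \) and \( L \).
\end{lem}

\begin{proof}
Fix \( s = 2^{-k} \).
For each dyadic interval \( I \) of length \( s \) and each component counted by \( n_u(I) \), choose a point of that component mapped to the midpoint of \( I \).
On any connected set containing two of the chosen points, \( u \) varies by at least \( s/2 \), whether or not the points come from the same interval.
The chosen points are therefore \( sr/(4L) \)-separated, and there are at most \( C(4L/s)^Q \) of them.
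Summing over \( k \) gives
\[
E(u) \leq C(4L)^Q \sum_{k \geq 0} 2^{-k(2-Q)}. \qedhere
\]
\end{proof}

\subsection{Cutoffs of small energy}
Let \( N \) be a neighborhood of \( p \in Z \).
A \emph{cutoff for} \( (p,N) \) is a continuous surjection \( Z \to [0,1] \) that equals \( 1 \) near \( p \) and vanishes outside \( N \).
A convex family \( \mathcal A \) of continuous functions \( Z \to [0,1] \) has \emph{bounded cutoffs} if there is a constant \( E_0 \) such that, for every \( p \) and \( N \), it contains a cutoff for \( (p,N) \) of energy at most \( E_0 \).

\begin{lem}
\label{lem:cutoff}
Suppose that \( \mathcal A \) has bounded cutoffs and that \( p \) is not a local cut point.
Then, for every neighborhood \( N \) of \( p \), the family \( \mathcal A \) contains cutoffs for \( (p,N) \) of arbitrarily small energy.
\end{lem}

\begin{proof}
We inductively choose connected open neighborhoods \( U_i \) of \( p \) and cutoffs \( \phi_i \in \mathcal A \) for \( (p,U_i) \) of energy at most \( E_0 \).
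We require that \( U_1 \subset N \), that \( \phi_i = 1 \) on \( U_{i+1} \), and one further condition.
Once \( \phi_{i+1} \) has been chosen, the set
\[
P_i = \{ \phi_i = 1 \} \cap \{ \phi_{i+1} = 0 \}
\]
is a compact subset of the connected open set \( U_i \ssm \{p\} \), so it lies in a continuum \( C_i \subset U_i \ssm \{p\} \).
The further condition is that \( U_{i+2} \) be disjoint from \( C_i \).

Let \( M \geq 4 \) be a power of two and set \( v = (\phi_1 + \dots + \phi_M)/M \).
This is a cutoff for \( (p,N) \) belonging to \( \mathcal A \).
We split the sum defining \( E(v) \) according to the length of \( I \).

The set where \( (i-1)/M < v < i/M \) is the set where \( 0 < \phi_i < 1 \), and there \( v = (i-1+\phi_i)/M \).
Hence the intervals of length at most \( 1/M \) contribute
\[
\frac{1}{M^2}\sum_{i=1}^M E(\phi_i) \leq \frac{E_0}{M},
\]
and \( n_v(I) \leq E_0+1 \) whenever \( |I| = 1/M \).

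Next let \( |I| = 2/M \), and let \( I_- \) and \( I_+ \) be the halves of \( I \).
Since \( Z \) is connected and locally connected, each component of \( v^{-1}(I) \) has a boundary point, which is mapped to an endpoint of \( I \).
A component counted by \( n_v(I) \) must then contain a point mapped to the midpoint of \( I_- \) or of \( I_+ \).
So \( n_v(I) \leq n_v(I_-) + n_v(I_+) \leq 2E_0+2 \), and these \( M/2 \) intervals contribute at most \( (4E_0+2)/M \).

Finally, if \( |I| \geq 4/M \), then its midpoint is \( i/M \) for some \( 2 \leq i \leq M-2 \), and \( v^{-1}(i/M) = P_i \).
On \( C_i \) we have \( \phi_{i-1} = 1 \) and \( \phi_{i+2} = 0 \), so \( |v - i/M| \leq 1/M \).
Thus \( P_i \subset C_i \subset v^{-1}(I) \) and \( n_v(I) = 1 \); these intervals contribute nothing.

Altogether \( E(v) \leq (5E_0+2)/M \), and \( M \) is as large as we please.
\end{proof}

\subsection{Compactness}

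\begin{prop}
\label{prop:compact}
Suppose that \( Z \) has no local cut points and that \( \mathcal A \) has bounded cutoffs.
Let \( \mathcal G \) be a group of homeomorphisms of \( Z \) such that the image of \( (u\circ g, v) \) has zero area for all \( u,v \in \mathcal A \) and \( g \in \mathcal G \).
Then every normalized sequence in \( \mathcal G \) has a subsequence converging uniformly to a homeomorphism.
In particular, the closure of \( \mathcal G \) in \( \Homeo(Z) \) is locally compact.
\end{prop}

\begin{proof}
Let \( g_n \) be normalized.
Passing to a subsequence, the graphs of the \( g_n \) converge in the Hausdorff sense to a closed set \( \mathcal R \subset Z \times Z \), which projects onto both factors.
By normalization, \( \mathcal R \) contains three pairs with distinct first coordinates and distinct second coordinates.

Fix \( p \in Z \) and let \( S = \{ z : (z,p) \in \mathcal R \} \).
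Our goal is to show that \( S \) is a single point.
Let \( W \) be the set of points having an open neighborhood \( U \) such that \( \mathcal R \cap (U \times Z) \subset U \times \{p\} \).
Then \( S \) is closed, \( W \) is open, and \( W \subset S \).

We claim that \( S \ssm W \) has at most one point.
Suppose it contains distinct points \( x \) and \( y \).
Choose a cutoff \( u \in \mathcal A \) of finite energy and connected open neighborhoods \( A \) of \( x \) and \( B \) of \( y \) such that \( u = 1 \) on \( A \) and \( u = 0 \) on \( B \).
As \( x,y \notin W \), there are pairs \( (x',p') \) and \( (y',p'') \) in \( \mathcal R \) with \( x' \in A \), \( y' \in B \) and \( p',p'' \neq p \).
Since \( Z \ssm \{p\} \) is connected, it contains a continuum \( C \) with \( p' \) and \( p'' \) in its interior.
By Lemma~\ref{lem:cutoff}, there is a cutoff \( v \in \mathcal A \) for \( (p, Z \ssm C) \) with
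\begin{equation}
\label{eq:small}
E(u)E(v) < 1/256.
\end{equation}
Let \( D \) be a connected open neighborhood of \( p \) on which \( v = 1 \).

The pairs \( (x,p) \), \( (y,p) \), \( (x',p') \) and \( (y',p'') \) all lie in \( \mathcal R \).
So, for large \( n \), each of \( g_n(A) \) and \( g_n(B) \) meets both \( C \) and \( D \).
It follows that \( (u \circ g_n^{-1}, v) \) maps the four connected sets \( g_n(A) \), \( g_n(B) \), \( C \) and \( D \) onto the right, left, bottom and top sides of the unit square, respectively.
The image of this map has zero area by hypothesis.
Lemma~\ref{lem:area} and \eqref{eq:invariance} now contradict \eqref{eq:small}, and the claim is proved.

Choose \( z_0 \in Z \) with \( S \ssm W \subset \{z_0\} \).
If \( S \) has more than one point, then \( S \ssm \{z_0\} = W \ssm \{z_0\} \) is nonempty, open and closed in the connected space \( Z \ssm \{z_0\} \).
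In that case \( W \supset Z \ssm \{z_0\} \), so every pair in \( \mathcal R \) has first coordinate \( z_0 \) or second coordinate \( p \).
This is incompatible with the three pairs above.
Hence \( S \) is a single point.

The same argument applies to the normalized sequence \( g_n^{-1} \), so \( \mathcal R \) is the graph of a bijection.
As \( \mathcal R \) is compact, this bijection is a homeomorphism, and the \( g_n \) converge to it uniformly.

For the last statement, let \( \mathcal O \) be an open neighborhood of the identity in \( \Homeo(Z) \) so small that every sequence in \( \mathcal O \) is normalized.
Then the closure of \( \mathcal G \cap \mathcal O \) in \( \Homeo(Z) \) is compact, and it contains \( \overline{\mathcal G} \cap \mathcal O \).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let all balls of \( Z \) be \( (C,Q) \)-thin with \( Q<2 \), and let \( \mathcal A \) be the family of Lipschitz functions \( Z \to [0,1] \).
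For \( p \in Z \) and small \( r \), Lemma~\ref{lem:lipschitz} applies to the function
\begin{equation}
\label{eq:bump}
z \mapsto \max\bigl\{0, \min\{1,\, 2 - 2d(p,z)/r\}\bigr\},
\end{equation}
so \( \mathcal A \) has bounded cutoffs.
It remains to check the area hypothesis of Proposition~\ref{prop:compact} for \( u,v \in \mathcal A \) and a quasisymmetric \( g \) with distortion function \( \eta \).

Let \( \{z_1,\dots,z_m\} \) be a maximal \( s \)-separated set, so that \( m = O(s^{-Q}) \) and the balls \( B(z_i,s) \) cover \( Z \).
Put \( \rho_i = \diam g(B(z_i,s)) \).
For \( i \neq j \), quasisymmetry gives \( \rho_i \leq 2\eta(1)\, d(g(z_i),g(z_j)) \).
Consequently, for \( \tau \leq \diam Z \), the number of indices with \( \rho_i \geq \tau \) is \( O(\tau^{-Q}) \), uniformly in \( s \).
Summing over dyadic values of \( \tau \), we see that \( \sum \rho_i^2 \) is bounded independently of \( s \).
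The area of the image of \( (u\circ g,v) \) is at most a constant times
\[
\sum_i \rho_i s \leq \Bigl(\sum_i \rho_i^2\Bigr)^{1/2} (ms^2)^{1/2} = O\bigl(s^{1-Q/2}\bigr),
\]
which tends to zero with \( s \).
\end{proof}

\subsection*{Aside: hyperbolic groups}
Before returning to graphs, we record a consequence of Theorem~\ref{thm:rigid} that is not needed later.
The (Ahlfors regular) \emph{conformal dimension} of the boundary of a hyperbolic group is the infimum of the dimensions of Ahlfors regular metrics quasisymmetric to a visual metric.
By \cite{Bowditch}, the boundary of a one-ended hyperbolic group has no local cut points unless the group is virtually Fuchsian or splits over a two-ended subgroup.

\begin{cor}
\label{cor:groups}
Let \( \Gamma \) be a one-ended hyperbolic group whose boundary has conformal dimension less than two and no local cut points.
Then there is a constant \( K_0 \) such that every quasi-isometry \( \Gamma \to \Gamma \) is at finite distance from a \( K_0 \)-quasi-isometry.
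\end{cor}

\begin{proof}
Give \( Z = \partial\Gamma \) an Ahlfors \( Q \)-regular metric, with \( Q<2 \), that is quasisymmetric to a visual metric.
It has Assouad dimension \( Q \), and it is linearly connected by \cite{BK}.
We use the standard dictionary between \( \Gamma \) and its boundary (see \cite{Paulin}).
Quasi-isometries, up to finite distance, correspond to quasisymmetric maps of \( Z \).
A family of these is induced by uniform quasi-isometries when it is uniformly quasi-M\"obius, that is, when it distorts the cross-ratio
\[
[x_1,x_2,x_3,x_4] = \frac{d(x_1,x_3)\,d(x_2,x_4)}{d(x_1,x_4)\,d(x_2,x_3)}
\]
by a single control function.
Also, \( \Gamma \) acts by uniformly quasi-M\"obius maps and cocompactly on triples of distinct points.

Let \( g_n \) be quasisymmetric and let \( q_n \) be quadruples with \( [q_n] \to 0 \); we claim that \( [g_n(q_n)] \to 0 \).
After composing on both sides with elements of \( \Gamma \), we may assume that the entries \( x_1,x_2,x_4 \) of \( q_n \) are uniformly separated, and that so are their images.
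Then \( d(x_1,x_3) \to 0 \).
The \( g_n \) are now normalized, hence equicontinuous by Theorem~\ref{thm:rigid}, and the claim follows.
Applying the claim to the inverses, with \( x_1 \) and \( x_2 \) exchanged, shows that \( [g_n(q_n)] \to \infty \) forces \( [q_n] \to \infty \).
Thus the supremum of \( [g(q)] \) over all quasisymmetric \( g \) and all \( q \) with \( [q] \leq t \) is finite and tends to zero with \( t \), as required.
\end{proof}

Neither hypothesis on the boundary can be dropped, as the fundamental groups of closed hyperbolic manifolds of dimensions two and three show.

\section{Slowly growing roughly transitive graphs are ladders}
\label{sec:ladders}

We now turn to the main theorems.

\begin{thm}
\label{thm:infinite}
Let \( G \) be an infinite roughly transitive graph and let \( o \) be a vertex.
If
\[
\liminf_{r\to\infty} \frac{\log V(o,r)}{\log r} < 2,
\]
then \( G \) is quasi-isometric to \( \bz \).
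\end{thm}

\begin{thm}
\label{thm:finite}
Let \( G_j \) be finite \( K \)-roughly transitive graphs with \( |G_j| \to \infty \).
If \( |G_j| = O(\diam(G_j)^\delta) \) for some \( \delta < 2 \), then the graphs \( G_j \), rescaled to have diameter one, converge to a circle in the Gromov--Hausdorff sense.
\end{thm}

There are three steps.
We first show that a bi-Lipschitz homogeneous geodesic space with enough thin balls is a line.
We then find a scale at which the graphs converge to such a space.
Lastly, we pass from this local information to the global shape of the graphs.

\subsection{Thin homogeneous spaces}
The first lemma is our version of the ladder argument of \cite{BV}: one separating point is copied along a geodesic.
The counting of complementary components in its proof is classical (compare \cite{Whyburn}).
A \emph{triod} is a union of three arcs that have one endpoint, the center, in common and are otherwise disjoint.

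\begin{lem}
\label{lem:ladder}
Let \( X \) be an unbounded, proper, geodesic, \( K \)-bi-Lipschitz homogeneous space.
If \( X \) has a local cut point, then \( X \) is isometric to \( \br \).
\end{lem}

\begin{proof}
Some point \( p \) cuts a ball \( B(p,\rho) \).
Moving \( p \) by homogeneity, we see that every point \( x \) cuts all of its connected open neighborhoods contained in \( B(x,\rho/K) \).
So, if \( U \) is a ball of radius \( \rho/(2K) \), then every point of \( U \) cuts \( U \).

Let \( c \subset U \) be an arc or a simple closed curve.
Call \( x \in c \) \emph{exceptional} if some component \( W_x \) of \( U \ssm \{x\} \) misses \( c \).
If \( x \) and \( y \) are distinct exceptional points, then \( W_x \cup \{x\} \) is a connected subset of \( U \ssm \{y\} \) that meets \( c \), so it is disjoint from \( W_y \).
The sets \( W_x \) are open and \( X \) is separable, so only countably many points of \( c \) are exceptional.

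Every point of a simple closed curve would be exceptional, so \( U \) contains no simple closed curve.
Now let \( \beta \subset U \) be a geodesic segment, and suppose that \( X \) contains a triod.
By homogeneity, each \( x \in \beta \) is the center of a triod in \( U \).
Its three legs lie in distinct components of \( U \ssm \{x\} \), since an arc joining two of them would produce a simple closed curve.
At most two of these components meet \( \beta \), so every point of \( \beta \) is exceptional, which is impossible.

Hence \( X \) contains no triod.
Every point sufficiently close to the midpoint of \( \beta \) then lies on \( \beta \), for otherwise a shortest path from it to \( \beta \) would create a triod.
By homogeneity, \( X \) is a \( 1 \)-manifold without boundary.
Being unbounded, proper and geodesic, it is isometric to \( \br \).
\end{proof}

\begin{prop}
\label{prop:line}
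Let \( X \) be an unbounded, proper, geodesic, \( K \)-bi-Lipschitz homogeneous space.
Suppose there are constants \( C \) and \( Q<2 \), and a set \( T \subset (0,\infty) \) accumulating at both \( 0 \) and \( \infty \), such that every ball with radius in \( T \) is \( (C,Q) \)-thin.
Then \( X \) is isometric to \( \br \).
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ladder}, it is enough to find a local cut point, so assume there is none.
Fix \( o \in X \).
If \( X \) has at least \( m \) ends, then for all large \( r \) it contains \( m \) points at distance \( r/2 \) from \( o \) that are \( (r/2) \)-separated.
Taking \( r \in T \) gives \( m \leq 2^QC \).
So \( X \) has finitely many ends, and \( Z = \hat X \) is a Peano continuum without local cut points.

Let \( \mathcal A \) be the family of continuous functions \( Z \to [0,1] \) that are Lipschitz on \( X \).
We check that it has bounded cutoffs.
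At a point \( p \in X \), use the functions \eqref{eq:bump} with \( r \in T \) small.
At an end \( e \), let \( \Omega \) be a component of some \( X \ssm \bar B(o,r_0) \) that leads to \( e \) and to no other end.
For \( r \in T \) with \( r > 2r_0 \), use the function equal to
\[
\max\bigl\{0, \min\{1,\, 2d(o,z)/r - 1\}\bigr\}
\]
at \( z \in \Omega \), to \( 1 \) at \( e \), and to \( 0 \) elsewhere.
It is locally \( (2/r) \)-Lipschitz on \( X \), hence globally so, as \( X \) is geodesic.
In both cases Lemma~\ref{lem:lipschitz} bounds the energy independently of \( r \).

Let \( \mathcal G \) be the group of all bi-Lipschitz homeomorphisms of \( X \), acting on \( Z \).
The space \( X \) has Hausdorff dimension at most \( Q \), so every Lipschitz image of it in the plane has zero area.
By Proposition~\ref{prop:compact}, the closure of \( \mathcal G \) in \( \Homeo(Z) \) is locally compact.
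This closure is second countable and preserves the finite set of ends, and it acts continuously, faithfully and transitively on \( X \).

The topological dimension of \( X \) is at most its Hausdorff dimension, which is less than two.
Theorem~\ref{thm:mz} therefore shows that \( X \) is a \( 1 \)-manifold.
But then every point is a local cut point, contrary to our assumption.
\end{proof}

\subsection{Choosing a scale}
A bound on the volume of one ball says little about any particular smaller scale.
The next lemma finds a scale with many well-behaved scales on both sides of it.

\begin{lem}
\label{lem:scale}
Let \( 1 \leq \delta < 2 \), let \( G_j \) be \( K \)-roughly transitive graphs, and let \( R_j \to \infty \).
Suppose that \( R_j \leq \diam G_j \) and that \( V(o_j,R_j) \leq R_j^\delta \) for some vertex \( o_j \) of \( G_j \).
Then, after passing to a subsequence, there are \( \lambda_j \to \infty \) with \( \lambda_j/R_j \to 0 \) such that, for every choice of base points \( x_j \in G_j \), the pointed spaces \( (G_j, d/\lambda_j, x_j) \) converge to \( (\br,0) \).
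\end{lem}

\begin{proof}
Fix \( Q \in (\delta,2) \), let \( N_j = \lfloor \log_2 R_j \rfloor \), and let \( V_j(r) \) be the minimum of \( V(x,r) \) over the vertices of \( G_j \).
For \( 0 \leq n \leq N_j \) put \( b_j(n) = \log_2 V_j(2^n) - Qn \).
Let \( A_j \) be the set of those \( n \) for which \( b_j(n) \leq b_j(m) \) whenever \( 0 \leq m \leq n \), that is,
\begin{equation}
\label{eq:good}
V_j(2^n) \leq 2^{Q(n-m)}\, V_j(2^m) \quad \text{for } 0 \leq m \leq n.
\end{equation}
We count these indices as in Pliss's lemma.
The running minimum of \( b_j \) drops only at elements of \( A_j \), and by at most \( Q \) each time, since \( V_j \) is non-decreasing.
As \( b_j(0) \geq 0 \) and \( b_j(N_j) \leq \delta - (Q-\delta)N_j \), we obtain
\begin{equation}
\label{eq:density}
\liminf_{j\to\infty} \frac{|A_j|}{N_j} \geq 1 - \frac{\delta}{Q} > 0.
\end{equation}

Next we turn \eqref{eq:good} into a packing bound at every vertex.
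Let \( n \in A_j \), put \( r = 2^n/(4K) \), and let \( 5K^2 \leq s \leq r \).
Let \( \Sigma \) be an \( s \)-separated set of vertices within distance \( r \) of a vertex \( x \).
Choose a vertex \( y \) with \( V(y,2^n) = V_j(2^n) \) and a \( K \)-quasi-isometry \( f \) with \( f(x) = y \).
Distinct points of \( \Sigma \) have images at distance at least \( s/(2K) \) from each other, and all the images are within \( 2^n/4+K \) of \( y \).
Let \( 2^m \) be the largest power of two not exceeding \( s/(5K) \).
The closed balls of radius \( 2^m \) about the images are then disjoint and contained in \( \bar B(y,2^n) \), so
\begin{equation}
\label{eq:packing}
|\Sigma| \leq \frac{V_j(2^n)}{V_j(2^m)} \leq 2^{Q(n-m)} \leq \Bigl(\frac{40K^2r}{s}\Bigr)^Q.
\end{equation}

To choose the scale, regard subsets of \( \bz \) as points of the compact space \( \{0,1\}^{\bz} \).
Let \( \mu_j \) be the distribution of the translate \( A_j - n \), where \( n \) is a uniformly random integer in \( [\sqrt{N_j}, N_j - \sqrt{N_j}] \).
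Along a subsequence, the \( \mu_j \) converge weakly to a shift-invariant probability measure \( \mu \).
By \eqref{eq:density}, the collection of sets containing \( 0 \) has positive measure.
By Poincar\'e recurrence, almost every set in this collection is unbounded above and below; choose such a set \( A \) in the support of \( \mu \).
Each neighborhood of \( A \) has positive \( \mu_j \)-measure for all large \( j \), so there are \( n_j \in [\sqrt{N_j}, N_j - \sqrt{N_j}] \) with \( A_j - n_j \to A \).
Put \( \lambda_j = 2^{n_j} \).
Then \( \lambda_j \to \infty \) and \( \lambda_j/R_j \to 0 \).

Let \( T = \{ 2^h/(4K) : h \in A \} \), and let \( x_j \in G_j \) be any base points.
For fixed \( r \in T \) and \( 0 < s \leq r \), the bound \eqref{eq:packing} holds in the rescaled graph \( (G_j,d/\lambda_j) \) for all large \( j \).
Since \( T \) is unbounded, Gromov's compactness criterion shows that every subsequence of \( (G_j,d/\lambda_j,x_j) \) has a further subsequence converging to a proper geodesic space \( X \).
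This space is unbounded because \( \diam(G_j)/\lambda_j \to \infty \).
Its balls with radius in \( T \) are \( ((80K^2)^Q,Q) \)-thin by \eqref{eq:packing}.
Finally, the additive errors of the rescaled \( K \)-quasi-isometries tend to zero, so by the Arzel\`a--Ascoli theorem \( X \) is \( K \)-bi-Lipschitz homogeneous.
Proposition~\ref{prop:line} shows that \( X \) is isometric to \( \br \).
As this holds for every subsequential limit, the lemma follows.
\end{proof}

\subsection{From local to global}
A \emph{chart} at a point \( y \) of a metric space is a map \( \psi \co B(y,10) \to \br \) with \( \psi(y) = 0 \) that changes distances by at most \( 1/100 \) and whose image comes within \( 1/100 \) of every point of \( [-9,9] \).

\begin{lem}
\label{lem:global}
Let \( Y \) be a geodesic space with a chart at every point, and let \( \mathcal N \) be a maximal \( 1 \)-separated subset of \( Y \).
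Then \( \mathcal N \) is \( 6 \)-bi-Lipschitz equivalent to \( \bz \) or to the vertex set of a finite cycle.
\end{lem}

\begin{proof}
Join distinct points \( p,q \in \mathcal N \) by an edge if \( d(p,q) \leq 3 \) and no third point \( z \in \mathcal N \) satisfies
\begin{equation}
\label{eq:between}
d(p,z) + d(z,q) \leq d(p,q) + 1.
\end{equation}

Fix \( y \in \mathcal N \) and a chart \( \psi \) at \( y \).
The points of \( \mathcal N \cap B(y,10) \) have \( 0.99 \)-separated images.
Let \( p,q \in \mathcal N \cap B(y,4) \) be distinct, with \( d(p,q) \leq 3 \).
A point \( z \) satisfying \eqref{eq:between} lies in \( B(y,8) \).
For a third point \( z \in \mathcal N \cap B(y,10) \), the quantity \( d(p,z)+d(z,q)-d(p,q) \) is at most \( 0.03 \) if \( \psi(z) \) lies between \( \psi(p) \) and \( \psi(q) \), and is at least \( 1.95 \) otherwise.
So \( p \) and \( q \) are joined exactly when their images are consecutive in \( \psi(\mathcal N \cap B(y,10)) \).

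Some point of \( Y \) is mapped within \( 0.01 \) of \( 1.5 \), and it is within distance \( 1 \) of \( \mathcal N \).
Hence some point of \( \mathcal N \) is mapped into \( [0.48,2.52] \), and similarly on the negative side.
It follows that \( y \) has exactly two neighbors.
Moreover, any \( q \in \mathcal N \) with \( d(y,q) \leq 3 \) is joined to \( y \) by a path of at most three edges, passing through the points whose images lie between \( 0 \) and \( \psi(q) \).

Now take distinct \( p,q \in \mathcal N \), divide a geodesic between them into \( \lceil d(p,q) \rceil \) pieces of length at most \( 1 \), and replace each division point by a point of \( \mathcal N \) within distance \( 1 \).
This yields a path of at most \( 3\lceil d(p,q)\rceil \leq 6\,d(p,q) \) edges from \( p \) to \( q \).
Conversely, the ends of an edge are at distance at most \( 3 \).
So \( \mathcal N \) is \( 6 \)-bi-Lipschitz equivalent to the vertex set of a connected \( 2 \)-regular graph, which is a line or a cycle.
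\end{proof}

\subsection{Proofs of Theorems~\ref{thm:infinite} and~\ref{thm:finite}}
In the situation of Lemma~\ref{lem:scale}, the space \( (G_j,d/\lambda_j) \) has a chart at every point once \( j \) is large.
Otherwise, we could take points without charts as base points and contradict the convergence to \( \br \).
Thus Lemma~\ref{lem:global} applies to \( (G_j,d/\lambda_j) \) for all large \( j \).

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
There are \( \delta \in [1,2) \) and \( R_j \to \infty \) with \( V(o,R_j) \leq R_j^\delta \).
Apply Lemma~\ref{lem:scale} with \( G_j = G \), and fix one large \( j \).
By Lemma~\ref{lem:global}, the space \( (G,d/\lambda_j) \) is quasi-isometric to \( \bz \) or to a finite cycle.
Since \( G \) is infinite and its balls are finite, it is unbounded, and so it is quasi-isometric to \( \bz \).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
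Put \( R_j = \diam G_j \), which tends to infinity.
After increasing \( \delta \), we may assume that \( 1 \leq \delta < 2 \) and that \( |G_j| \leq R_j^\delta \) for large \( j \).
By Lemmas~\ref{lem:scale} and~\ref{lem:global}, every subsequence has a further subsequence along which \( (G_j,d/R_j) \) contains a \( (\lambda_j/R_j) \)-dense set that is \( 6 \)-bi-Lipschitz equivalent to the vertex set of a cycle with edges of length \( \lambda_j/R_j \to 0 \).
Passing to a subsequence once more, the spaces \( (G_j,d/R_j) \) converge to a geodesic space of diameter one that is bi-Lipschitz equivalent to a circle.
Such a space is isometric to the circle of length two.
The limit does not depend on the subsequence, so the whole sequence converges to it.
\end{proof}

The inequality \( Q<2 \) was needed for the series in Lemma~\ref{lem:lipschitz} to converge.
For a growth function such as \( r^2/\log r \) the scaling limits have Hausdorff dimension two, and our argument says nothing.
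So, although the critical exponent is now determined, the following refinement remains.

\begin{question}
\label{q:borderline}
Is every infinite roughly transitive graph with \( V(o,r) = o(r^2) \) quasi-isometric to \( \bz \)?
\end{question}

\end{document}
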